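\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[a4paper,margin=1in]{geometry}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbf F}
\renewcommand{\P}{\mathbf P}\newcommand{\A}{\mathbf A}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}\newcommand{\cT}{\mathcal T}\newcommand{\m}{\mathfrak m}
\newcommand{\CH}{\operatorname{CH}}\newcommand{\Spec}{\operatorname{Spec}}
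\newcommand{\rk}{\operatorname{rk}}\newcommand{\pr}{\operatorname{pr}}

\begin{document}
\title[Higher Chow groups of Fano varieties]{Higher Chow groups of zero cycles and Frobenius nilpotence for Fano varieties in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth Fano variety over an algebraically closed field of characteristic $p>0$. We prove that Frobenius is nilpotent on $H^i(X,\cO_X)$ for every $i>0$. Equivalently, the \'etale cohomology of $X$ and its higher Chow groups of zero cycles, both with $\Z/p^n$-coefficients, are those of a point. There is no restriction on $p$ or on the dimension.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}
Let $X$ be a smooth projective variety of dimension $d\ge1$ over an algebraically closed field $k$ of characteristic $p>0$. Ren's comparison of Bloch's cycle complex with the coherent dualizing complex \cite{Ren} gives
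\begin{equation}\label{ren}
\CH_0(X,q;\Z/p)=H^{d-q}(X,\omega_X)^{C-1},
\end{equation}
where $C$ is the Cartier operator. By Serre duality this group is zero if and only if Frobenius is nilpotent on $H^q(X,\cO_X)$, that is, if and only if the \'etale cohomology group $H^q(X,\F_p)$ is zero. The vanishing theorems of \cite{Ren} come from situations where the coherent cohomology itself vanishes. In this article we treat Fano varieties, for which it need not.

Let us recall what is known. In characteristic zero, a Fano variety has $H^i(X,\cO_X)=0$ for $i>0$ by Kodaira vanishing. In characteristic $p$ this remains true in dimension at most three \cite{SB}. However, Waldron and Witaszek \cite{WW} have constructed a smooth Fano fourfold with $H^1(X,\cO_X)\ne0$, which is not even separably uniruled. The general substitute is Esnault's theorem \cite{Es} that $H^i(X,W\cO_X)\otimes\Q=0$ for $i>0$. Its proof decomposes a multiple of the diagonal, and so says nothing about torsion. With $\F_p$-coefficients the case $i=1$ is known \cite{CL}. Baudin, Bernasconi and Kawakami \cite{BBK} raised the problem of vanishing up to Frobenius nilpotence for Fano varieties. They solved it, allowing klt singularities, for surfaces and for threefolds with $p>3$. We solve it for smooth varieties of every dimension.

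\begin{theorem}[Section \ref{sec-app}]\label{main}
Suppose that $-K_X$ is ample, or more generally that $-(K_X+\Delta)$ is ample for an effective $\Q$-divisor $\Delta$ such that $(X,\Delta)$ is strongly $F$-regular. Then for all $i>0$ and $n\ge1$:
\begin{enumerate}
\item $H^i(X,\Z/p^n)=0$;
\item Frobenius is nilpotent on $H^i(X,W_n\cO_X)$;
\item $\CH_0(X,i;\Z/p^n)=0$.
\end{enumerate}
\end{theorem}

Strong $F$-regularity is a local condition, and no Frobenius splitting of $X$ is assumed. It holds if $\Delta$ has multiplicity $<1$ everywhere, so the theorem applies whenever $-K_X$ is nef and big. The proof uses neither resolution of singularities nor the minimal model program. It does not cover singular Fano varieties.

\begin{corollary}[Section \ref{sec-app}]\label{cor}
Let $X$ be as in Theorem \ref{main}.
\begin{enumerate}
\item (Divisibility) $\CH_0(X,q)$ is uniquely $p$-divisible for all $q\ge1$.
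\item (Cones) For every ample line bundle $L$, the cone $\Spec\bigoplus_{m\ge0}H^0(X,L^m)$ has $\F_p$-rational singularities in the sense of \cite{BBK}.
\item (Fixed points) The fixed locus of a finite $p$-group acting on $X$ is nonempty and connected, and has no higher cohomology with $\F_p$-coefficients.
\item (Cohomological dimension) For every embedding $X\subsetneq\P^N$, coherent sheaves on $\P^N\setminus X$ have no cohomology in degrees $\ge N-d$.
\end{enumerate}
\end{corollary}

We now describe the structure of the proof and the origin of its ingredients.

In Part 1 we find a finite purely inseparable cover of $X$ whose tangent sheaf has only positive slopes (Theorem \ref{cover}). The cover is usually singular. For globally $F$-regular varieties such covers were constructed by Jovinelly, Lehmann and Riedl \cite{JLR}. We use towers of quotients by foliations, as Shen did \cite{Sh}, and Bost's slope method \cite{Bo}. The Fano condition enters through an iteration of the Cartier operator, in the spirit of the positivity theorems of Patakfalvi and Ejiri \cite{Pa,Ej}.

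In Part 2 we show that any smooth projective variety with such a cover is $\F_p$-acyclic (Theorem \ref{acyclic}). We join a variable point of $X$ to a fixed point by a family of curves, and deform these curves to Artin--Schreier covers depending on many parameters. At infinity in the parameter space the two marked points collide in a wild singularity, and a class in $H^i(X,\F_p)$ cannot distinguish them there. A Lefschetz argument carries this equality back to the original family. The idea of moving a cover until it degenerates is borrowed from Graber, Harris and Starr \cite{GHS}.

Part 3 deduces the statements above. Throughout, $H$ is a very ample line bundle on $X$, $K=k(X)$, and $F$ is the absolute Frobenius. Cohomology with finite coefficients is \'etale.

\part{The covers}
\section{Slopes on purely inseparable covers}
\subsection{Preliminaries: the slope filtration}
A \emph{cover} is the normalization $\rho:Y\to X$ of $X$ in a finite extension of $K$ inside $K^{1/p^\infty}$. Every cover is dominated by one of the smooth covers $X^{1/p^e}$. When discussing slopes we discard closed subsets of codimension $\ge2$, so that covers are smooth and torsion free sheaves are vector bundles. For such a sheaf $\cG$ on $Y$ put
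\[\deg\cG=c_1(\cG)\cdot\rho^*H^{d-1}/\deg\rho.\]
This is invariant under pullback. By \cite[Theorem 2.7]{La}, for $e\gg0$ the Harder--Narasimhan filtration of the pullback of $\cG$ to $X^{1/p^e}$ has strongly semistable quotients. We call it the \emph{slope filtration}. Its slopes, counted with ranks, are the \emph{slopes} of $\cG$, and the extreme ones are denoted $L_{\min}(\cG)$ and $L_{\max}(\cG)$. Slope filtrations are respected by morphisms, and are compatible with tensor products \cite[Theorem 6.1]{La}. Transport of structure gives a sheaf $\cG^{1/p}$ on $Y^{1/p}$, whose slopes are those of $\cG$ divided by $p$.

We write $\mu_1(Y)\ge\dots\ge\mu_d(Y)$ for the slopes of $T_Y$, and $\lambda(Y)=-\mu_d(Y)=L_{\max}(\Omega_Y)$.

\begin{definition}
A cover $\rho:Y\to X$ is \emph{$\epsilon$-nef} if $L_{\min}(\rho_*\cG)\ge L_{\min}(\cG)-\epsilon$ for all torsion free $\cG$ on $Y$.
\end{definition}

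Locally $F^e_*\cO_X$ is generated by monomials in local coordinates with exponents $<p^e$. Hence
\begin{equation}\label{gg}
F^e_*(L\otimes H^{d(p^e-1)})\text{ is globally generated if the line bundle $L$ is.}
\end{equation}
Fix $A=H^a$ with $a\ge d$, such that $A\otimes\omega_X^{-1}\otimes H^{-d}$ is globally generated and $H^j(X,A^l)=0$ for $j,l>0$.

\begin{lemma}\label{bound}
Every cover satisfies $\deg T_Y\le\deg T_X+\deg A$.
\end{lemma}
\begin{proof}
By \eqref{gg}, $\mathcal Hom(F^e_*\cO_X,A)=F^e_*(\omega_X^{1-p^e}\otimes A^{p^e})$ is globally generated. Since $\rho_*\cO_Y\subset F^e_*\cO_X$ for large $e$, there is a nonzero map $\rho_*\cO_Y\to A$. It is a section of $\omega_{Y/X}\otimes\rho^*A$.
\end{proof}

\subsection{The cover associated to a foliation}
A \emph{foliation} on $Y$ is a saturated subsheaf $\cF\subset T_Y$ closed under brackets and $p$-th powers. Its conormal sheaf is $\cN=(T_Y/\cF)^\vee$. The \emph{associated cover} is $Y'=(Y/\cF)^{1/p}$, which lies between $Y^{1/p}$ and $Y$. One has $\Omega_{Y/(Y/\cF)}=\cF^\vee$. After pullback to $Y^{1/p}$ one has $\Omega_{Y'/Y}=\cN^{1/p}$ and an exact sequence \cite{Ek}
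\begin{equation}\label{ek}
0\to(T_Y/\cF)^{1/p}\to T_{Y'}\to\cF\to0.
\end{equation}

Let $\pi$ be a finite purely inseparable morphism of height one between smooth varieties. The powers of the ideal of the diagonal filter $\pi^*\pi_*\cG$ with quotients
\begin{equation}\label{trunc}
\cG\otimes\mathrm T^l(\Omega_\pi),\qquad0\le l\le(p-1)\rk\Omega_\pi.
\end{equation}
Here $\mathrm T^l$ is the truncated symmetric power, with basis the monomials of degree $l$ with exponents $<p$. It is both a quotient and a subbundle of the $l$-th tensor power (cf.\ \cite{Su}). In particular:

\begin{lemma}\label{nef}
If $Y$ is $\epsilon$-nef and $L_{\min}(\cN)\ge-\epsilon'$ with $\epsilon'\ge0$, then $Y'$ is $(\epsilon+d\epsilon')$-nef.\qed
\end{lemma}

\begin{lemma}\label{gap}
Suppose $\mu_r(Y)>\mu_{r+1}(Y)$. Either the step of rank $r$ in the slope filtration of $T_Y$ is defined on $Y$, or there is a foliation with $\cN\ne0$ and $L_{\min}(\cN)\ge\mu_r(Y)-\mu_{r+1}(Y)$.
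\end{lemma}
\begin{proof}
Let $e$ be minimal such that this step is a subsheaf $\cE$ of $F^{e*}T_Y$, and suppose $e>0$. By Cartier descent, the second fundamental form $\cE\otimes(F^{e*}T_Y/\cE)^\vee\to\Omega_Y$ of the canonical connection is nonzero. Let $\cN$ be the saturation of its image. Then $L_{\min}(\cN)\ge p^e(\mu_r-\mu_{r+1})$. In a horizontal basis at the generic point, $\cE$ is the graph of a matrix $(a_{ij})$, and $\cN$ is spanned by the $da_{ij}$. The derivations killing all $a_{ij}$ form the required foliation.
\end{proof}

\begin{lemma}\label{step}
If $\mu_1(Y)>0$ and $\lambda(Y)\ge0$, there is a foliation with $\cN\ne0$ and $L_{\min}(\cN)\ge\lambda(Y)/p^{d-1}$.
\end{lemma}
\begin{proof}
Let $r<d$ be the largest index with $p\mu_r>\mu_{r+1}$. It exists because $\mu_1>0\ge\mu_d$. By maximality $\mu_{r+1}\le-\lambda/p^{d-2}$, and therefore $\mu_r-\mu_{r+1}>\lambda/p^{d-1}$. By Lemma \ref{gap} we may assume that the step of rank $r$ is a subsheaf $\cF\subset T_Y$. Both $2\mu_r$ and $p\mu_r$ exceed $\mu_{r+1}$. So the bracket $\cF\otimes\cF\to T_Y/\cF$ and the $p$-th power map $F^*\cF\to T_Y/\cF$ vanish. Thus $\cF$ is a foliation with $L_{\min}(\cN)=-\mu_{r+1}$.
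\end{proof}

\section{Construction of a cover with positive tangent sheaf}
\subsection{Towers of foliations}
\begin{proposition}\label{tower}
Suppose that $\deg T_X>0$ and that $\lambda(Y)\ge0$ for all covers $Y$. Then for every $\epsilon>0$ there is $b\in K\setminus k$ such that each root $b^{1/p^j}$ lies in the function field of some $\epsilon$-nef cover.
\end{proposition}
\begin{proof}
\emph{Step 1.} Start from $X$, and pass repeatedly to the cover associated to the foliation of Lemma \ref{step}. These covers are $0$-nef. By \eqref{ek}, each step increases $\deg T_Y$ by $(1-1/p)\deg\cN\ge\lambda(Y)/p^d$. So $\lambda(Y)$ tends to $0$ by Lemma \ref{bound}, while $\mu_1(Y)\ge(\deg T_X)/d$.

Call a cover \emph{$\theta$-small} if it is $\theta$-nef and $\lambda\le\theta$. Let $r$ be the largest integer such that for every $\theta>0$ some $\theta$-small cover satisfies $\lambda<\theta\mu_r$. We have just seen that $r\ge1$, and $r<d$ by assumption. By maximality there is $\Lambda\ge\max(1,1/\epsilon)$ such that
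\begin{equation}\label{max}
\mu_{r+1}(Y)\le\Lambda\lambda(Y)\quad\text{for all $\Lambda^{-1}$-small covers }Y.
\end{equation}

\emph{Step 2.} Put $\theta=1/(8d\Lambda^2)$. Choose a $\theta$-small cover $Y_0$ with $\lambda(Y_0)<\theta\mu_r(Y_0)$, and put $c=\mu_r(Y_0)/2>0$. We construct $\Lambda^{-1}$-small covers $Y_j$ with $\mu_r(Y_j)\ge c$ and $\lambda_j:=\lambda(Y_j)\le\lambda_0/p^j$.

Given $Y_j$, we have $\mu_r(Y_j)-\mu_{r+1}(Y_j)\ge c-\Lambda\lambda_0>\lambda_j=L_{\max}(\Omega_{Y_j})$. This excludes the second case of Lemma \ref{gap}. So the step of rank $r$ is a subsheaf $\cF_j\subset T_{Y_j}$, and it is a foliation by the slope argument of Lemma \ref{step}. Let $Y_{j+1}$ be the associated cover. By \eqref{ek}, $\lambda_{j+1}\le\lambda_j/p$. By Lemma \ref{nef} and \eqref{max}, $Y_{j+1}$ is $(\theta+d\Lambda\sum_{l\le j}\lambda_l)$-nef. Hence it is $\Lambda^{-1}$-small.

Consider a quotient of $T_{Y_{j+1}}$ which is a semistable step of its slope filtration together with all lower steps, chosen to contain the slope $\mu_r(Y_{j+1})$. It has rank $d-r+s$ with $s\ge1$, and degree at most $s\mu_r(Y_{j+1})+d\Lambda\lambda_j$ by \eqref{max}. By \eqref{ek} it contains a quotient of $(T_{Y_j}/\cF_j)^{1/p}$, and the cokernel is a quotient of $\cF_j$ of rank $\ge s$. So its degree is at least $s\mu_r(Y_j)-d\lambda_j$. Therefore
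\[\mu_r(Y_{j+1})\ge\mu_r(Y_j)-2d\Lambda\lambda_j.\]
The total loss is at most $4d\Lambda\lambda_0\le c$, and the induction continues.

\emph{Step 3.} The fields $K_j=k(Y_j)^{p^j}$ form a decreasing sequence. Let $Y_0=Z_0\to Z_1\to\cdots$ be the corresponding normal varieties and $\pi_j:Z_0\to Z_j$. The sheaf $\Omega_{Z_l/Z_{l+1}}$ has rank $r$ and slopes $\le-cp^l$. Iterating \eqref{trunc} gives a filtration of $\pi_j^*\pi_{j*}H^m$. Each quotient has a weight $w\ge0$ and slopes $\le m\deg H-cw$. Moreover the quotients of weight $\le w$ have total rank $\le(w+1)^r$, by counting monomials in $r$ variables.

The image of $H^0(X,H^m)\otimes\cO$ in this sheaf has degree $\ge0$. So at least half of its rank lies in weights $\le2m\deg H/c$, and its rank is at most $2(2m\deg H/c+1)^r$. Regard $H^0(X,H^m)$ as a subspace of $K$. The rank in question is the dimension of its $K_j$-span. Since $r<d$, we can fix $m$ such that a $k$-basis $s_1,\dots,s_N$ is linearly dependent over every $K_j$.

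The dimension of the $K_j$-span is nondecreasing in $j$, so one subset of the $s_l$ is a basis for all large $j$. Expand one of the remaining $s_l$ in this basis. The coefficients lie in $\bigcap_jK_j$, and one of them is not in $k$. A suitable $p$-power $b$ of it lies in $K$, and $b^{1/p^j}\in k(Y_j)$.
\end{proof}

\subsection{Iteration of the Cartier operator}
\begin{proposition}\label{cartier}
Let $X$ be as in Theorem \ref{main}. Then the conclusion of Proposition \ref{tower} fails for some $\epsilon>0$.
\end{proposition}
\begin{proof}
For a line bundle $L$ and $s\in H^0(X,L)$, let $\sigma_e(s)$ be the largest $t$ such that $s$, as a section of $F^e_*L$, lies in the part of slopes $\ge t$. Then
\begin{gather*}
\sigma_e(s)\ge0,\qquad\sigma_e(s+s')\ge\min(\sigma_e(s),\sigma_e(s')),\qquad\sigma_e(ss')\ge\sigma_e(s)+\sigma_e(s'),\\
\sigma_e(\phi(s))\ge\sigma_{e+e'}(s)\quad\text{for every $\cO_X$-linear }\phi:F^{e'}_*L\to L'.
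\end{gather*}
Let $\tau_e$ be the largest number such that the sections $s$ of $A$ with $p^e\sigma_e(s)\ge\tau_e$ generate $A$. Then $\tau_e\ge0$ and $\tau_0=\deg A$.

For an effective divisor $B$, the iterated Cartier operator $C^e:F^e_*(\omega_X^{1-p^e}(-B))\to\cO_X$ is surjective at $x$ if and only if the equation of $B$ is not in $\m_x^{[p^e]}$. By strong $F$-regularity we can fix $e_0$ such that this holds everywhere for $e=e_0$ and $B=\lceil p^{e_0}\Delta\rceil=:p^{e_0}\Delta_0$, and such that $-K_X-\Delta_0$ is ample. Effective divisors of bounded degree have bounded multiplicities and bounded numerical classes. So there is $\beta>0$ such that every effective $\Q$-divisor $B$ of degree $\le3\beta$ has multiplicities $<p^{-e_0}$, and has $-K_X-\Delta_0-B$ ample. Choose $J$, then $Q=p^{e_1}>d+2$, then $\epsilon$, with
\[J\beta>2\deg A,\qquad\Bigl(1-\frac{d+2}Q\Bigr)^J\ge\frac12,\qquad\epsilon=\beta/Q^J.\]

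Suppose that $b$ exists for this $\epsilon$. Let $G$ be its divisor of zeros, with canonical section $s_G$. For positive $t\in\Z[1/p]$, the divisor $tG$ becomes integral on some $\epsilon$-nef cover $Y$. The sheaf $\rho_*\cO_Y(tG)$ has slopes $\ge t\deg G-\epsilon$, and it embeds in $F^e_*\cO_X(tp^eG)$ for large $e$. Hence
\begin{equation}\label{root}
\sigma_e(s_G^{tp^e})\ge t\deg G-\epsilon\qquad(e\gg0).
\end{equation}
We claim that
\begin{equation}\label{rec}
\tau_e\ge\Bigl(1-\frac{d+2}Q\Bigr)\tau_{e+e_1}+\beta\qquad(0\le e\le Je_1).
\end{equation}
This gives $\tau_0\ge J\beta/2>\deg A$, a contradiction.

To prove \eqref{rec}, choose $t$ such that $B=tp^eG$ has degree between $2\beta$ and $3\beta$. Let $Q'=p^{e_2}$ be large. Then $L=\omega_X^{1-Q'}(-Q'\Delta_0-Q'B)$ is a globally generated line bundle. By \eqref{root}, the canonical section $s$ of $\cO_X(Q'\Delta_0+Q'B)$ satisfies $p^e\sigma_{e+e_2}(s)\ge\beta$. As $Q'B$ has multiplicities $<p^{e_2-e_0}$, the operator $C^{e_2-e_0}$ maps $sL$ onto $\omega_X^{1-p^{e_0}}(-p^{e_0}\Delta_0)$. So $C^{e_2}$ maps $sL$ onto $\cO_X$. Applying \eqref{gg} twice, we see that $A$ is generated by the sections
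\[C^{e_1}\bigl(v\cdot C^{e_2-e_1}(sh)\bigr),\qquad v\in H^0(X,A^{Q-1}),\quad h\in H^0(X,L\otimes A^{Q'/Q}).\]
Such a section has $\sigma_e\ge\sigma_{e+e_1}(v)+\sigma_{e+e_2}(s)$.

Choose $d+1$ sections generating $A$ on which $p^{e+e_1}\sigma_{e+e_1}\ge\tau_{e+e_1}$, and let $V$ be their span. Their Koszul complex shows that $H^0(A^l)=V\cdot H^0(A^{l-1})$ for $l\ge d+2$. Hence $p^{e+e_1}\sigma_{e+e_1}(v)\ge(Q-d-2)\tau_{e+e_1}$ for all $v$, and \eqref{rec} follows.
\end{proof}

Since $-K_X$ is big, $\deg T_X>0$. The two propositions therefore give:

\begin{theorem}\label{cover}
Let $X$ be as in Theorem \ref{main}. Then $X$ has a cover $Y$ with $L_{\min}(T_Y)>0$.\qed
\end{theorem}

\part{The curves}
\section{Preliminaries: ample sheaves and flows}
\subsection{Ample sheaves on curves}
Let $\cG$ be a coherent sheaf with full support on a projective scheme $Z$. We call $\cG$ \emph{ample} if $\cO(1)$ is ample on $\P(\cG)$. This condition is open in families. For an effective $1$-cycle $\gamma$ on $Z$, over any algebraically closed extension of $k$, put
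\[\vartheta(\gamma)=\inf\{\cO(1)\cdot\tilde\gamma\mid\tilde\gamma\text{ an effective $1$-cycle on $\P(\cG)$ with $\Q$-coefficients pushing forward to }\gamma\}.\]
The function $\vartheta$ is additive, and is bounded below by a constant multiple of the degree. It cannot increase under specialization, because $\tilde\gamma$ can be specialized too. On an integral curve it is the nef threshold of $\cO(1)$ with respect to a fibre. Thus $\cG$ is ample on a curve if and only if $\vartheta>0$ on each component, and $\vartheta>1$ is an open condition in a family of smooth connected curves. For a vector bundle on a smooth curve, $\vartheta=L_{\min}$.

\begin{lemma}\label{frob}
Let $\pi:W\to S$ be a projective family of curves over a variety, $\cG$ a coherent sheaf with full support which is ample on the fibres, and $\cL$ a line bundle. For $e\gg0$ we have $H^1(W_s,F^{e*}\cG\otimes\cL)=0$ for all $s$.
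\end{lemma}
\begin{proof}
On one fibre this holds for every coherent $\cL$. Indeed, $H^1$ is right exact and ignores sheaves of finite support, so we reduce to ample bundles on the normalizations of the components. Let $\cO(1)$ be relatively ample. It follows that for some $e$ the sheaf $\cE=F^{e*}\cG(-1)$ is generically globally generated on $W_s$, and $R^1\pi_*\cE=0$ near $s$. Then also $R^1\pi_*(\m_s\cE)=0$, so sections lift. Near $s$ we obtain a map $\cO(1)^{\oplus N}\to F^{e*}\cG$ whose cokernel has finite support on each fibre. Pull it back by powers of $F$, and use Serre vanishing and quasi-compactness.
\end{proof}

\begin{lemma}\label{restr}
Let $Z\subset\P^N$ be a smooth projective variety of dimension $\ge2$. Let $\cG$ be locally free outside codimension two, with $L_{\min}(\cG)>0$. Then for suitable degrees $a_j$ the sheaf $\cG$ is ample on the generic complete intersection curve $\Gamma$ of multidegree $(a_j)$.
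\end{lemma}
\begin{proof}
Let $r=\rk\cG$, and choose $c\ge1$ with $T_Z(c)$ globally generated. Replace $\cG$ by a Frobenius pullback whose ordinary minimal slope $\mu_{\min}$ exceeds $rc\deg Z$. By the Mehta--Ramanathan theorem \cite{MR}, for suitable $a_j$ we have $\mu_{\min}(\cG|_\Gamma)>rc\deg\Gamma$.

We regard $\Gamma$ as a curve over the function field of the space of equations. Harder--Narasimhan filtrations are unchanged by extension of this field. The curve $\Gamma$ is a localization of the total space of $\bigoplus M_{a_j}$ over $Z$, where $M_a=\ker(H^0(\P^N,\cO(a))\otimes\cO_Z\to\cO_Z(a))$. Each $M_a(1)$ is globally generated. So $\Omega_{\Gamma/k}$ is an extension of subsheaves of direct sums of copies of $\cO(c)$.

Let $\cE$ be semistable on $\Gamma$. By Cartier descent, a proper nonzero step $\cE'$ of the Harder--Narasimhan filtration of $F^*\cE$ is not horizontal. So there is a nonzero map $\cE'\to(F^*\cE/\cE')(c)$, and consecutive slopes of this filtration differ by at most $c\deg\Gamma$. Therefore every bundle $\cE$ of rank $r$ satisfies $\mu_{\min}(F^*\cE)\ge p\mu_{\min}(\cE)-rc\deg\Gamma$. Iterating gives $L_{\min}(\cG|_\Gamma)>0$.
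\end{proof}

\subsection{Flows on a singular variety}
A \emph{flow} on a variety $X'$ consists of a line bundle $\cL$ and a morphism to $X'$ from the completion of its total space along the zero section, restricting to the identity on that section. Its derivative is a map $\cL\to T_{X'}$.

\begin{lemma}\label{flow}
A projective variety $X'$ has finitely many flows whose derivatives generate $T_{X'}$ on the smooth locus.
\end{lemma}
\begin{proof}
The smooth locus is covered by finitely many complements of Cartier divisors $B$, each with \'etale coordinates $x_1,\dots,x_d$. We claim that the translation $x_l\mapsto x_l+\tau$ defines a flow with $\cL=\cO(-2bB)$ for $b\gg0$.

Let $\Spec R$ be an affine open on which $B$ has an equation $\delta$. Write $R[1/\delta]=k[x,y]/(G)$ with $\partial G/\partial y$ invertible. The increment $\eta$ of $y$ is the solution of an equation $\eta=\alpha\tau+P(\tau,\eta)$, where the polynomials $P$ have order $\ge2$ and all coefficients lie in $R[1/\delta]$. Substitute $\tau=\delta^{2b}\tau'$ and $\eta=\delta^b\eta'$. For large $b$ we get an equation of the same form over $R$, so $\eta'$ has entries in $\tau'R[[\tau']]$. Each generator of $R$ is a polynomial in $x,y$. For large $b$ its translate therefore lies in $R[[\tau']]$.
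\end{proof}

\section{Construction of the family $W$}
In this section and the next, $\nu:X\to X'$ is a finite purely inseparable morphism onto a normal variety, with $L_{\min}(\nu^*T_{X'})>0$. Let $\cT\subset T_{X'}$ be the subsheaf generated by the derivatives of the flows of Lemma \ref{flow}.

\begin{proposition}\label{family}
There exist a smooth quasi-projective variety $S$ with a morphism $\pr:S\to X$, a flat projective family of curves $W\to S$, a section $w$, a relative effective Cartier divisor $D\subset W$, and morphisms $f_0,f_1:W\to X'$, such that:
\begin{enumerate}
\item $\pr^*:H^i(X,\cO_X)\to H^i(S,\cO_S)$ is injective for all $i$;
\item $W\to S$ is smooth along $w$, and $D$ is relatively ample and disjoint from $w$;
\item $f_0w=\nu\circ\pr$, and $f_1w$ is constant;
\item $f_0$ and $f_1$ map the support of $D$ to one and the same smooth point of $X'$;
\item $f_0^*\cT$ and $f_1^*\cT$ are ample on every fibre.
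\end{enumerate}
\end{proposition}
\begin{proof}
The map $\pr$ will be a composite of vector bundles and of open immersions with complement of codimension $>d$. This ensures (1).

Choose $x_0\ne x_1$ in $X$ with $\nu(x_0)$ a smooth point. Let $Z$ be the blow-up of $X\times X$ at $(x_0,x_0)$, with exceptional divisor $E$. Let $f_0,f_1:Z\to X'$ be the two projections followed by $\nu$, and put $\cG=f_0^*\cT\oplus f_1^*\cT$. On $X\times X$ this sheaf has $L_{\min}>0$ for $H\boxtimes H$, as one sees by restricting quotients of its Frobenius pullbacks to general fibres of both projections. Let $a_1,\dots,a_{2d-1}$ be as in Lemma \ref{restr}.

\emph{Step 1: complete intersections.} Let $M_0$ be very ample on $Z$, and embed $Z$ by $M=M_0\otimes(H\boxtimes H)^{la_1\cdots a_{2d-1}}$. Let $V$ be the space of $(2d-1)$-tuples of forms of degree $3d+2$, and $V_x$ the subspace of tuples vanishing at $(x,x_1)$. Let $V'\subset V$ be the open set of tuples defining an integral curve in $Z$. Let $V''\subset V'$ be the open set where this curve is smooth and has $\vartheta>1$.

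By Benoist's theorem \cite{Be}, on a projective variety of dimension $\ge2$ the forms of degree $e$ which fail to cut out an irreducible, generically reduced divisor have codimension $\ge e-1$. Apply this successively, noting that complete intersections in $Z$ are Cohen--Macaulay. We find that $V\setminus V'$ has codimension $\ge3d+1$. Hence $V_x\setminus V'$ has codimension $\ge d+2$ in $V_x$.

For $l\gg0$, every $V_x$ meets $V''$. Indeed, the generic curve of $V_x$ is smooth. Specialize its $j$-th equation to a product of general sections of $M_0$ through $(x,x_1)$ and of independent generic forms of degree $a_j$ on $X\times X$. The limit cycle consists of at least $l^{2d-1}$ curves as in Lemma \ref{restr}, and a remainder of $M_0$-degree $O(l^{2d-2})$. So $\vartheta>1$ for large $l$, independently of $x$. We fix such an embedding.

The spaces $V_x\otimes H^0(\P^1,\cO(d))$ form a vector bundle over $X$. Let $S_1$ be the open set of elements with all values in $V'$ and some value in $V''$. Its complement has codimension $>d$, because the values at $d+1$ points are independent. We get a flat family $\Sigma\to S_1\times\P^1$ of integral Gorenstein curves in $Z$, with a section $\sigma$ given by $(x,x_1)$. These curves have positive intersection with $E$, so they are not contained in $E$. Thus $E$ pulls back to a relatively ample relative Cartier divisor $D$, disjoint from $\sigma$. Let $\delta$ be its equation.

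\emph{Step 2: moving the section.} The fibres of $\Sigma$ may be singular along $\sigma$. To obtain a smooth marked point, we move $\sigma$ as a generalized divisor in the sense of \cite{Ha}. Let $\cI$ be the ideal of $\sigma$. Since the fibres are Gorenstein curves, $\cI^\vee$ is flat and commutes with base change \cite[Theorem 1.10]{AK}. Fix $r$ large enough that $\cI^\vee(rD)$ is globally generated with $H^1=0$ on all fibres, and that its direct image $\cB$ on $S_1\times\P^1$ has rank $\ge d+2$. Fix $l_0$ such that for all $s\in S_1$ the bundle $\cB_s(l_0-1)$ on $\P^1$ is globally generated and $h^0(\cB_s(l_0))>d+\rk\cB$.

Let $l\ge l_0$. A nonzero $\phi\in H^0(\P^1,\cB_s(l))$ is an injection of $\cI$ into a line bundle on the integral surface $\Sigma_s$. Its image defines a subscheme $W_\phi\subset\Sigma_s$, and these subschemes form a flat family. Let $c$ be the coordinate on $\P^1$. We consider the sections
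\[\phi=\delta^r+c\psi,\qquad\psi\in H^0(\P^1,\cB_s(l-1)).\]
The pairs $(s,\psi)$ form a vector bundle over $S_1$. Let $S_2$ be the open set where $\phi$ vanishes at no point of $\P^1$. Its complement has codimension $\ge\rk\cB-1>d$. Over $S_2$ the map $\phi$ is injective on every curve $\Sigma_{s,c}$, so the universal subscheme $W$ is finite and flat over $S_2\times\P^1$. Its fibre at $c=0$ is $\sigma\sqcup rD$. Hence $W\to S_2\times\P^1$ is \'etale along $w:=\sigma|_{c=0}$.

Let $S\subset S_2$ be the open set where $D\cap W_\phi$ is finite, and $\cO(D)$ and $\cG$ are ample on $W_\phi$. The curves $W_\phi$ are Cohen--Macaulay, so (2)--(5) hold over $S$. It remains to show that $S_2\setminus S$ has codimension $>d$ for $l\gg0$.

\emph{Step 3: positivity.} Fix a closed point $s\in S_1$. Degrees are now taken in $Z\times\P^1$, and the constants $C_j$ are independent of $s$ and $l$. Choose distinct nonzero $c_1,\dots,c_{l-l_0}\in k$ such that the curves $\Sigma_{s,c_j}$ belong to $V''$. Let $\phi$ be the geometric generic point of a subvariety of codimension $\le d$ in the fibre of $S_2$ over $s$.

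The closure of this subvariety in the projective space of $H^0(\cB_s(l))$ has codimension $<d+\rk\cB$. So it meets the linear subspace of sections $\phi'\prod_j(c-c_j)$ with $\phi'\in H^0(\cB_s(l_0))$. Thus the cycle of $W_\phi$ specializes to $[W_{\phi'}]+\sum_j[\Sigma_{s,c_j}]$, where $W_{\phi'}$ has bounded degree. Let $\Gamma$ be a reduced irreducible component of $W_\phi$. Its specialization is a subcycle of $[W_{\phi'}]$ plus some number $N$ of the curves $\Sigma_{s,c_j}$. Consequently
\[\vartheta(\Gamma)\ge N-C_1,\qquad D\cdot\Gamma\ge N-C_1,\qquad\deg\Gamma\le C_1(N+1).\]
The components of $D\cap\Sigma_s$ also have bounded degree. Hence $\phi\in S$, unless $W_\phi$ contains an integral curve of degree $\le C_2$ dominating $\P^1$.

Such curves form a family of dimension $\le C_3$. Containing a given one imposes a nontrivial linear condition on each value $\phi(c_j)$, and these values are independent. So the exceptional $\phi$ have codimension $\ge l-l_0-C_3$, which exceeds $d$ for large $l$.
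\end{proof}

\section{The Artin--Schreier deformation}
Fix $i>0$, a class $\xi\in H^i(X',\F_p)$, a family as in Proposition \ref{family}, and an integer $m>2i+\dim S$.

\subsection{Definition of the curves $C_u$}
Let $\delta$ be the equation of $D$. We use it to trivialize $\cO(D)$ near $w$. Choose $N$ such that at least $m+\dim S$ positive integers less than $N$ are prime to $p$. Then choose $n$ such that the direct image $\mathcal U$ of $\cO(pnD-w)$ on $S$ surjects onto $\cO(-w)/\cO(-Nw)$. The relative differential maps $\mathcal U$ onto a subbundle of $\Omega_{W/S}/\Omega_{W/S}(-(N-1)w)$ of rank $\ge m+\dim S$.

Let $\cA$ be a line bundle on $S$ with $\mathcal U\otimes\cA^p$ globally generated, and let $h_1,\dots,h_m$ be general sections. By a dimension count, the germs at $w$ of $dh_1,\dots,dh_m$ are linearly independent on every fibre.

Let $P=\P(\cO_S\oplus\cA^{\oplus m})$, with homogeneous coordinates $u_0,\dots,u_m$. Define a finite flat cover $C$ of $W\times_SP$, inside the total space of $\cO(nD)\boxtimes\cO_P(1)$, by
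\begin{equation}\label{AS}
y^p-(u_0\delta^n)^{p-1}y=\sum_{j=1}^mu_j^ph_j.
\end{equation}
For $a\in\F_p$, the equation $y=au_0\delta^n$ defines a section $w_a:P\to C$ above $w$. All the $w_a$ coincide where $u_0=0$. The open set $P^\circ=\{u_0\ne0\}$ is a vector bundle over $S$, and over it $C$ is \'etale above $W\setminus D$.

Over the zero section of $P^\circ$, the family $C$ becomes a union $C_0$ of $p$ copies of $W$, indexed by $a$. The subring $\cO_{C_0}\subset\cO_W^{\oplus p}$ contains the ideal $\cO_W(-(p-1)nD)^{\oplus p}$. Compose $\nu,f_0,f_1$ with a high relative Frobenius $X'\to X'^{(p^e)}$, and replace $X'$, its flows and $\xi$ by their twists. This replaces $f_j^*\cT$ by $F^{e*}f_j^*\cT$. For large $e$, both $f_j$ are constant on the scheme $(p-1)nD$. They then glue to a morphism $f:C_0\to X'$, equal to $f_0$ on the copy $a=0$ and to $f_1$ on the others. Applying Lemma \ref{frob} with $\cL=\cO(-(p-1)nD)$, we may also assume
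\begin{equation}\label{H1}
H^1(C_{0,s},f^*\cT)=0\quad\text{for all }s\in S.
\end{equation}
The morphism $f$ gives a map from $S$ to the reduced scheme $\operatorname{Hom}_{P^\circ}(C,X'\times P^\circ)_{\mathrm{red}}$.

\subsection{Flatness over the parameters}
\begin{lemma}\label{flat}
The image of $S$ has a quasi-projective open neighbourhood $M$ in this scheme which is locally flat over $\A^m$, the map to $\A^m$ being given by a local trivialization of $P^\circ\to S$.
\end{lemma}
\begin{proof}
Let $R$ be the completed local ring at a closed point of the image, and set $u_0=1$. It suffices to show that $u=(u_1,\dots,u_m)$ is a regular sequence in $R$. Let $f:C_R\to X'$ be the universal map. Introduce variables $v=(v_1,\dots,v_m)$, and let $\widehat C$ be the $v$-adic formal curve over $R[[v]]$ obtained by replacing $u$ with $u+v$ in \eqref{AS}. We claim that $f$ extends to $\widehat C$.

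Cover $C_R$ by two affine opens: the complement $U_1$ of the preimage of $D$, and a neighbourhood $U_2$ of this preimage which $f$ maps into the smooth locus. On $U_1$ the deformation $\widehat C$ is trivial, since it is \'etale over $W$. On $U_2$ the target is smooth. So $f$ has extensions $f^{(1)},f^{(2)}$ to the two formal opens.

Suppose that they agree modulo $(v)^j$ on the overlap. Their difference modulo $(v)^{j+1}$ is a section of $f^*\cT\otimes(v)^j/(v)^{j+1}$ on $U_1\cap U_2$. By \eqref{H1} and Nakayama's lemma, it is a difference of sections over $U_1$ and $U_2$. As $U_l$ is affine, the section over $U_l$ lifts to sections of the pullbacks under $f^{(l)}$ of the line bundles of our flows, vanishing modulo $(v)^j$. Move $f^{(l)}$ along these flows, one after the other. We get new extensions, unchanged modulo $(v)^j$, which agree modulo $(v)^{j+1}$. Passing to the limit proves the claim.

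Since $R[[v]]$ is reduced, the extension defines a homomorphism $R\to R[[v]]$. It is the identity modulo $v$ and sends $u$ to $u+v$. Extend it to $R[[v]]$ by fixing $v$. We obtain an automorphism carrying $u$ to the regular sequence $u+v$. So $u$ is regular.
\end{proof}

\subsection{Vanishing at infinity}
Let $f:C_M\to X'$ be the universal map. Choose a reduced scheme $\overline M$, projective over $P$, containing $M$ as a dense open. After modifications which are isomorphisms over $M$, we may assume that:
\begin{enumerate}
\item[(a)] $\overline M\setminus M$ is the support of a Cartier divisor;
\item[(b)] the closure in $C_{\overline M}\times X'$ of the graph of $f$ has fibres of dimension $\le1$ over $\overline M$;
\item[(c)] $fw_0$ and $fw_1$ extend to morphisms $\overline M\to X'$;
\item[(d)] $\overline M$ is integrally closed in $M$.
\end{enumerate}
For (b) we use flattening \cite[I, 5.2.2]{RG}. Put $M_\infty=\{u_0=0\}\subset\overline M$ and
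\[\eta=(fw_0)^*\xi-(fw_1)^*\xi\in H^i(\overline M,\F_p).\]

\begin{lemma}\label{infty}
The class $\eta$ vanishes on $M_\infty$.
\end{lemma}
\begin{proof}
Let $C'\subset C_{\overline M}$ be the preimage of the smooth locus of $W\setminus D$ over $S$. It is smooth over $M$. Let $\Gamma$ be the integral closure in $C'_M$ of the closure of the graph of $f$ in $C'\times X'$. The map $\Gamma\to C'$ is proper, and $f$ extends to $\Gamma$. By (c) and (d), $w_0$ and $w_1$ lift to sections of $\Gamma\to\overline M$.

Over $M_\infty$ we have $w_0=w_1$ in $C'$. Let $T\subset\Gamma$ be the preimage of this common section. We show that the proper morphism $T\to M_\infty$ has $\F_p$-acyclic fibres. Then $H^i(M_\infty,\F_p)\to H^i(T,\F_p)$ is bijective. Both lifted sections induce its inverse, and the lemma follows.

Let $R_0$ be the henselian local ring of $\overline M$ at a closed point of $M_\infty$, and $t\in R_0$ an equation of the divisor in (a). Let $z$ be a local equation of $w$. The henselian local ring of $C'$ at the corresponding point of $w_0$ is
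\[R=R_0\{z\}[y]/(y^p-u_0^{p-1}y-h),\]
where $R_0\{z\}$ is the henselization of $R_0[z]$ at the origin. By the choice of the $h_j$, we have $\partial h/\partial z\not\equiv0$ modulo $\m_{R_0}$.

So $C'\to\overline M$ is smooth at the generic point of $\Spec R/\m_{R_0}R$, and $C'$ is integrally closed in $C'_M$ near this point by (d). By (b), $\Gamma\to C'$ is finite near this point, hence an isomorphism. The locus in $\Spec R$ where $\Gamma_R\to\Spec R$ is not an isomorphism is therefore finite over $R_0$. It is contained in $V(g,t)$ for some monic $g\in R_0[z]$ which is a power of $z$ modulo $\m_{R_0}$. Put $U=\Spec R\setminus V(g,t)$.

The sequence $g,t$ is regular. Thus $H^0(U,\cO)=R$, and $U$ is connected. Moreover
\[H^1(U,\cO)=E[1/t]/E,\qquad E=R[1/g]/R=\bigoplus_{j<p}E_0\,y^j,\]
where $E_0$ is the module of fractions $r/g^l$ with $r\in R_0[z]$ and $\deg r<\deg g^l$. Expansion at $z=\infty$ embeds $E_0[1/t]$ in $z^{-1}R_0[1/t][[z^{-1}]]$, and $E_0$ consists of the elements with coefficients in $R_0$.

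We claim that $F-1$ is injective on $E[1/t]/E$. Let $\alpha=\sum_{j\le l}\alpha_jy^j$, with $l<p$, satisfy $F\alpha-\alpha\in E$. Since $F(y^j)=(u_0^{p-1}y+h)^j$, the coefficient of $y^l$ gives
\[u_0^{(p-1)l}\alpha_l^p-\alpha_l\in E_0.\]
By induction on the exponent of $z^{-1}$, all coefficients of $\alpha_l$ lie in $R_0$. So $\alpha_ly^l\in E$, and the claim follows by induction on $l$. As $F-1$ is surjective on $R$, the Artin--Schreier sequence gives $H^1(U,\F_p)=0$.

The scheme $\Gamma_R$ contains $U$ as a dense open and is integrally closed in it. The same holds for its \'etale covers and the preimage of $U$. Hence $\Gamma_R$ is connected, and a torsor on it which is trivial on $U$ is trivial. By proper base change, our fibre of $T$ is connected and has $H^1(-,\F_p)=0$. It is proper of dimension $\le1$, so it has no higher $\F_p$-cohomology.
\end{proof}

\subsection{The Lefschetz argument}
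\begin{lemma}\label{lef}
The image of $\eta$ in $H^i(M,\cO_M)$ is zero.
\end{lemma}
\begin{proof}
Let $j$ be the inclusion of $\overline M\setminus M_\infty$. By Lemma \ref{infty}, $\eta$ comes from $H^i(\overline M,j_!\F_p)$. For every $l$, the map $j_!\F_p\to\cO$ factors through the ideal $(u_0^l)\simeq\cO(-l)$. Let $\pi:\overline M\to P$ be the projection and $\cK=R\pi_*\cO$. Then the image $\eta'$ of $\eta$ in $H^i(P,\cK)$ comes from $H^i(P,\cK(-l))$ for all $l$.

As $P$ is smooth, $\cK$ is perfect. It lies in degrees $\ge0$, so $\mathcal H^a(\cK^\vee)$ is supported in codimension $\ge a$. Dualizing a truncation of $\cK^\vee$ gives a triangle
\[\cK'\to\cK\to\cK''\xrightarrow{+1},\qquad\cK'=(\tau_{\ge m-i}\cK^\vee)^\vee,\quad\cK''=(\tau_{<m-i}\cK^\vee)^\vee.\]
The support $B$ of $\cK'$ has dimension $\le\dim S+i$. By duality for $g:P\to S$,
\[Rg_*\cK''(-l)=\bigl(Rg_*(\tau_{<m-i}\cK^\vee\otimes\omega_{P/S}(l))\bigr)^\vee[-m].\]
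For $l\gg0$ this lies in degrees $>i$, by Serre vanishing. So $H^i(P,\cK''(-l))=0$, and $\eta'$ comes from $H^i(P,\cK')$. In particular $\eta'$ vanishes outside $\pi^{-1}B$.

By Lemma \ref{flat}, the local rings of $M$ at points of $\pi^{-1}B$ have depth $\ge m-\dim B>i$. Hence $H^i_{M\cap\pi^{-1}B}(M,\cO)=0$, and $\eta'|_M=0$.
\end{proof}

\begin{theorem}\label{acyclic}
Let $X$ be a smooth projective variety having a cover $Y$ with $L_{\min}(T_Y)>0$. Then $H^i(X,\F_p)=0$ for all $i>0$.
\end{theorem}
\begin{proof}
Purely inseparable morphisms do not change \'etale cohomology. So we may replace $X$ by a cover $X^{1/p^e}$ dominating $X':=Y$, and use the notation above. Pull back the class of Lemma \ref{lef} along $S\to M$. Since $f_1w$ is constant, the image of $\pr^*\nu^*\xi$ in $H^i(S,\cO_S)$ is zero. By Proposition \ref{family}(1), $\nu^*\xi$ maps to zero in $H^i(X,\cO_X)$. Now $F-1$ is surjective on the finite dimensional space $H^{i-1}(X,\cO_X)$, so $H^i(X,\F_p)\to H^i(X,\cO_X)$ is injective. Thus $\xi=0$.
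\end{proof}

\part{Applications}
\section{Higher Chow groups and geometry of Fano varieties}\label{sec-app}
\begin{proof}[Proof of Theorem \ref{main}]
Theorems \ref{cover} and \ref{acyclic} give $H^i(X,\F_p)=0$. The part of $H^i(X,\cO_X)$ on which Frobenius is bijective is spanned by this group, so Frobenius is nilpotent. By Serre duality the Cartier operator is nilpotent on $H^{d-i}(X,\omega_X)$, and \eqref{ren} gives $\CH_0(X,i;\Z/p)=0$. This is the case $n=1$. The general case follows by filtering $\Z/p^n$ by powers of $p$, and $W_n\cO_X$ by powers of the Verschiebung.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) The group $\CH_0(X,q)/p$ embeds in $\CH_0(X,q;\Z/p)$, and $\CH_0(X,q)[p]$ is a quotient of $\CH_0(X,q+1;\Z/p)$.

(2) The total space of $L^{-1}$ gives a resolution $\pi$ of the cone, whose reduced fibres are points or $X$. So $R^i\pi_*\F_p=0$ for $i>0$.

(3) This is Smith's argument. By induction on the order of the group, it suffices to treat an automorphism $\sigma$ of order $p$ of a projective scheme $Y$ with $H^*(Y,\F_p)=\F_p$. Let $\cE$ be the direct image of $\F_p$ on $Y/\sigma$. For $\{\alpha,\beta\}=\{1-\sigma,(1-\sigma)^{p-1}\}$, checking on stalks gives exact sequences
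\[0\to\beta\cE\to\cE\to\alpha\cE\oplus\F_{p,Y^\sigma}\to0.\]
They imply $\sum_j\dim H^j(Y^\sigma,\F_p)\le1$. Filtering $\cE$ by powers of $1-\sigma$ gives $\chi(Y^\sigma,\F_p)\equiv1$ modulo $p$. So $H^*(Y^\sigma,\F_p)=\F_p$.

(4) Let $R/I$ be the homogeneous coordinate ring of $X$. For $j\le d$, the module $H^j_\m(R/I)$ has finite length, and its degree zero part is the reduced cohomology of $\cO_X$ in degree $j-1$. So Frobenius is nilpotent on it. By Lyubeznik's theorem \cite[Theorem 1.1]{Ly}, this is equivalent to $H^{N+1-j}_I(R)=0$. Thus the sheaves $\cO(l)$ on $\P^N\setminus X$ have no cohomology in degrees $\ge N-d$. The same follows for all coherent sheaves by descending induction on the degree.
\end{proof}

\begin{thebibliography}{BBK}
\bibitem[AK]{AK} A. Altman, S. Kleiman, \emph{Compactifying the Picard scheme}, Adv. Math. 35 (1980).
\bibitem[BBK]{BBK} J. Baudin, F. Bernasconi, T. Kawakami, \emph{The Frobenius--stable version of the Grauert--Riemenschneider vanishing theorem fails}, arXiv:2312.13456.
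\bibitem[Be]{Be} O. Benoist, \emph{Le th\'eor\`eme de Bertini en famille}, Bull. Soc. Math. France 139 (2011).
\bibitem[Bo]{Bo} J.-B. Bost, \emph{Algebraic leaves of algebraic foliations over number fields}, Publ. Math. IH\'ES 93 (2001).
\bibitem[CL]{CL} A. Chambert-Loir, \emph{Points rationnels et groupes fondamentaux: applications de la cohomologie $p$-adique}, Ast\'erisque 294 (2004).
\bibitem[Ej]{Ej} S. Ejiri, \emph{Notes on Frobenius stable direct images}, J. Algebra 633 (2023).
\bibitem[Ek]{Ek} T. Ekedahl, \emph{Foliations and inseparable morphisms}, Proc. Sympos. Pure Math. 46, Part 2 (1987).
\bibitem[Es]{Es} H. Esnault, \emph{Varieties over a finite field with trivial Chow group of 0-cycles have a rational point}, Invent. Math. 151 (2003).
\bibitem[GHS]{GHS} T. Graber, J. Harris, J. Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. 16 (2003).
\bibitem[Ha]{Ha} R. Hartshorne, \emph{Generalized divisors on Gorenstein schemes}, $K$-Theory 8 (1994).
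\bibitem[JLR]{JLR} E. Jovinelly, B. Lehmann, E. Riedl, \emph{Globally $F$-regular varieties are rationally chain connected}, arXiv:2611.25068.
\bibitem[La]{La} A. Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. 159 (2004).
\bibitem[Ly]{Ly} G. Lyubeznik, \emph{On the vanishing of local cohomology in characteristic $p>0$}, Compos. Math. 142 (2006).
\bibitem[MR]{MR} V. B. Mehta, A. Ramanathan, \emph{Semistable sheaves on projective varieties and their restriction to curves}, Math. Ann. 258 (1982).
\bibitem[Pa]{Pa} Zs. Patakfalvi, \emph{Semi-positivity in positive characteristics}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).
\bibitem[RG]{RG} M. Raynaud, L. Gruson, \emph{Crit\`eres de platitude et de projectivit\'e}, Invent. Math. 13 (1971).
\bibitem[Ren]{Ren} F. Ren, \emph{Bloch's cycle complex and coherent dualizing complexes in positive characteristic}, arXiv preprint (2021).
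\bibitem[Sh]{Sh} M. Shen, \emph{Foliations and rational connectedness in positive characteristic}, J. Algebraic Geom. 19 (2010).
\bibitem[SB]{SB} N. I. Shepherd-Barron, \emph{Fano threefolds in positive characteristic}, Compos. Math. 105 (1997).
\bibitem[Su]{Su} X. Sun, \emph{Direct images of bundles under Frobenius morphism}, Invent. Math. 173 (2008).
\bibitem[WW]{WW} J. Waldron, J. Witaszek, \emph{An irregular smooth Fano fourfold in positive characteristic}, arXiv:2609.29924.
\end{thebibliography}
\end{document}
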